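# The antipode in odd dimension, and Hopf algebras of dimension p, pq and pqr

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the antipode of a Hopf algebra of odd dimension n satisfies S^{2n} = id in every characteristic other than 2. In characteristic 0 this settles the classification in infinitely many dimensions pqr, starting with 105. It also shows that every unimodular Hopf algebra of odd dimension pqr is semisimple. The same method classifies Hopf algebras of dimension pq in every characteristic larger than p and q, and completes the classification in prime dimension in all characteristics.

## 1. Introduction

Throughout, k is an algebraically closed field of characteristic c ≥ 0, and H is a Hopf algebra over k of finite dimension n. We write G(H) for its group of grouplike elements. We call H *trivial* if it is a group algebra or the dual of one.

### Previous results

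Let c = 0. Zhu [Z] proved that H is trivial if n is prime. Beattie and Dăscălescu [BD] proved this for n = 14, and for n = pq with odd primes p < q ≤ min(3p+1, 13). Further cases are due to Etingof and Gelaki [EG3] and to Ng, who settled n = 2q [N2] and q ≤ 4p+11 [N3]. Recently Zhen, Liu and Yu [ZLY] settled all dimensions pq.

Andruskiewitsch [A, Question 6.5] asked whether H is semisimple whenever n is square-free. Beyond two prime factors, the cases I know are n = 30 [F], pointed H [AN], and quasitriangular H [Na, BYZ].

For c > 0, even prime dimension p was open. Ng and Wang [NW] settled the cases c = p, c = 2 and p < 4c, and Etingof [E] improved the constant 4. For arbitrary H of dimension pq, I know only what follows formally from characteristic 0: triviality for all sufficiently large c, with no explicit bound.

### New results

**Theorem 1.**

**(a)** Let c = 0 and n = pqr, with odd primes p < q < r. Then H is semisimple if any one of the following holds:

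1. r is not of the form ip + jq with integers i, j ≥ 1;
2. {|G(H)|, |G(H\*)|} ≠ {p, q};
3. H or H\* is unimodular.

**(b)** Let n = pq with primes p < q, and let c = 0 or c > q. Then H is trivial.

**(c)** Let n = p be a prime different from c. Then H ≅ k[C_p].

Condition 1 depends only on n. It holds for

n = 105, 231, 385, 429, 455, 627, 663, 715, 1001, among others.

By parity it holds whenever r < 2p + q. By Bertrand's postulate it therefore holds for every product of three consecutive odd primes. Semisimple Hopf algebras of dimension pqr are classified in [ENO, §9], so the classification in all these dimensions is now complete.

Part (b) is new for c > 0. For c = 0 its proof is independent of [BD], [N2] and [ZLY]. Part (c), together with the case c = p from [NW], completes the classification in prime dimension.

Theorem 1 rests on two results about arbitrary odd dimensions. Let g ∈ G(H) and α ∈ G(H\*) be the distinguished grouplike elements, and put

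L = lcm(ord g, ord α).

It is classical that L divides n and S^{4L} = id. The possible factor 2 in the order of S² was the obstacle in [N1, N3]. We show that it does not occur.

**Theorem 2.** If n is odd and c ≠ 2, then S^{2L} = id. In particular, the order of S² is odd and divides n.

**Theorem 3.** Let c = 0, let n be odd, and suppose H is not semisimple. Then n/L is a sum of primes (repetitions allowed), each of which divides L.

For example, if n is odd and square-free and |G(H)|·|G(H\*)| is a prime power, then H is semisimple, however many prime factors n has.

**What remains open.** I do not settle Andruskiewitsch's question in general. For odd n = pqr and c = 0, one configuration remains: r = ip + jq and {|G(H)|, |G(H\*)|} = {p, q}, with neither H nor H\* unimodular. Dimension 2pq is not treated.

**Method.** A rotation operator provides an m-th root of a scalar multiple of (S²)^{⊗(m−1)}, over a field independent of m. We take m to be a high power of a prime ℓ and pass to the ℓ-adic limit. The operator itself is familiar from Hopf cyclic cohomology [CM] and Frobenius–Schur indicators [KSZ]. Section 5 adapts an argument of [ZLY] and is needed only for conditions 2 and 3.

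## 2. Standard facts

Put σ = S². Write Δ(h) = h₁ ⊗ h₂, and h ↼ f = f(h₁)h₂ for f ∈ H\*. Choose a left integral Λ ∈ H and a right integral λ ∈ H\* with λ(Λ) = 1. The automorphism σ preserves the line kΛ, so σ(Λ) = γΛ for some scalar γ.

**(F1)** (Nichols–Zoeller [NZ]) If K is a Hopf subalgebra, every (H,K)-Hopf module is free over K. In particular, H is free over K.

**(F2)** (Radford [R1]) S⁴ is the composite of conjugation by g and the dual of conjugation by α, and these two automorphisms commute. Hence σ^{2L} = id. Also L | n by (F1).

**(F3)** (Radford [R2]) For a ∈ H and f ∈ H\*, the map h ↦ σ(h ↼ f)a has trace λ(a)f(Λ). In particular Tr σ = λ(1)ε(Λ), which is nonzero exactly when both H and H\* are semisimple. The bilinear form λ(xy) is nondegenerate, and λ(xy) = λ(σ(y ↼ α)x).

**(F4)** (Larson–Radford [LR]) If c = 0, then H is semisimple if and only if H\* is.

**(F5)** If n is a prime or a product of two distinct primes, and H and H\* are semisimple, then H is trivial.

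For c = 0, (F5) is in [Z, EG1]. For c > 0, H lifts to a Hopf algebra over the Witt vectors with semisimple generic fibre [EG2]. So H is commutative or cocommutative. Being semisimple and cosemisimple, it is trivial.

**(F6)** (Lam–Leung [LL]) If a sum of w complex N-th roots of unity is zero, then w is a sum of primes dividing N.

## 3. Rotation and the proof of Theorem 2

**Lemma 4.** Let K ⊂ k be a finitely generated field, ℓ ≠ c a prime, and ξ ∈ k a root of unity of order divisible by ℓ. There is an integer a with the following property. For every j ≥ a and every square matrix A over K, the algebraic multiplicity of ξ as an eigenvalue of A^{ℓ^j} is divisible by ℓ^{j−a}.

*Proof.* Enlarge K so that it contains ξ, and also √−1 if ℓ = 2. A finitely generated field contains only finitely many roots of unity. Let ω generate the group of ℓ-power roots of unity in K, and let ℓ^a be its order.

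The element ω is not an ℓ-th power in K. If ℓ = 2, it is not in −4K⁴ either, because −4 = (1+√−1)⁴. So the polynomial t^{ℓ^{j−a}} − ω is irreducible over K [La, VI, Theorem 9.1].

Suppose μ^{ℓ^j} = ξ. Then μ is a root of unity of order divisible by ℓ^{j+1}, so K(μ) contains a root of this polynomial. Hence ℓ^{j−a} divides [K(μ):K].

The generalized ξ-eigenspace of A^{ℓ^j} is A-stable and defined over K. The characteristic polynomial of A on it is a product of minimal polynomials of such elements μ. Its degree is therefore divisible by ℓ^{j−a}. ∎

Let H act on H^{⊗m} by diagonal left multiplication, and let I_m be the space of invariants. Define

E_m(x₁ ⊗ ⋯ ⊗ x_m) = σ(x_m) ⊗ x₁ ⊗ ⋯ ⊗ x_{m−1}.

**Lemma 5.**

(a) E_m preserves I_m. From now on, E_m denotes its restriction to I_m.

(b) (E_m)^m is conjugate to the operator γσ^{⊗(m−1)} on H^{⊗(m−1)}.

(c) Let W = H^{⊗(d−1)} and J = σ^{⊗(d−1)}. Then (E_{md})^d is conjugate to E_m ⊗ C on I_m ⊗ W^{⊗m}, where

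C(w₁ ⊗ ⋯ ⊗ w_m) = J(w_m) ⊗ w₁ ⊗ ⋯ ⊗ w_{m−1}.

*Proof.* (a) An element x of a tensor product of two modules is invariant if and only if

(S(h) ⊗ 1)x = (1 ⊗ h)x for all h ∈ H.  (1)

Necessity follows from 1 ⊗ h = (S(h₁) ⊗ 1)Δ(h₂). Conversely, (1) gives (h₁ ⊗ h₂)x = (h₁S(h₂) ⊗ 1)x = ε(h)x.

Let x = Σ v ⊗ w ∈ H^{⊗(m−1)} ⊗ H be invariant. Applying (1) to S⁻¹(h) gives

Σ S(h)σ(w) ⊗ v = Σ σ(S⁻¹(h)w) ⊗ v = Σ σ(w) ⊗ hv.

So E_m x ∈ H ⊗ H^{⊗(m−1)} satisfies (1).

For (b) and (c), let H act on H ⊗ W through the first factor only. The standard map

Φ_d : H ⊗ W → H^{⊗d},  h ⊗ w ↦ h·(1 ⊗ w),

is an isomorphism of H-modules. Since σ is a Hopf automorphism, Φ_d intertwines σ ⊗ J with σ^{⊗d}.

(b) The map Φ_m identifies Λ ⊗ H^{⊗(m−1)} with I_m, and (E_m)^m is the restriction of σ^{⊗m}.

(c) On (H^{⊗d})^{⊗m}, the d-th power of the rotation moves the last block to the front and applies σ^{⊗d} to it. Transport it by (Φ_d)^{⊗m}, and collect the factors W, on which H acts trivially. ∎

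Fix a finitely generated field K ⊂ k containing the structure constants of H in some basis. Every I_m and every E_m is defined over this one field.

**Proof of Theorem 2.** Put θ = σ^L and δ = γ^L. By (F2), θ² = id, so δ = ±1. Let H₊ and H₋ be the eigenspaces of θ. The integer f = dim H₊ − dim H₋ is odd.

Take m = 2^j and A = (E_m)^L. By Lemma 5(b), A^m is conjugate to δθ^{⊗(m−1)}. So −1 is an eigenvalue of A^m with multiplicity

(n^{m−1} − δf^{m−1})/2.

By Lemma 4, this number is divisible by 2^{j−a} for all j ≥ a, where a is independent of j. Multiplying by 2nf gives

f·n^m ≡ δn·f^m (mod 2^{j−a}).

Since n and f are odd, n^m ≡ f^m ≡ 1 (mod 2^j). Thus f ≡ δn (mod 2^{j−a}) for all large j, and so f = ±n. Since θ(1) = 1, we have H₊ ≠ 0. Therefore f = n and θ = id. ∎

## 4. Proof of Theorem 3

**Lemma 6.** Suppose c does not divide n. There is a σ-stable subspace X ⊂ H with

dim X = n/L and Tr(σ|X) = Tr(σ)/L.

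If ord g = L, one may take X = He, where e = (1 + g + ⋯ + g^{L−1})/L.

*Proof.* Choose subgroups A ≤ ⟨g⟩ and B ≤ ⟨α⟩ of coprime orders with |A||B| = L. If ord g = L, take B = 1. Let e_A and e_B be the averaging idempotents.

By coprimality, β(a) = 1 for all a ∈ A and β ∈ B. Hence (ha) ↼ β = (h ↼ β)a. So π(h) = (h ↼ e_B)e_A is a projection, and it commutes with σ. Let X be its image.

The map h ↦ h ↼ e_B is the transpose of left multiplication by e_B on H\*. By (F1), its image Y has dimension n/|B|. The space Y is a right coideal stable under right multiplication by A, so it is free over k[A] by (F1). Thus X = Ye_A has dimension n/L.

The defining properties of integrals give λ(a) = 0 for a grouplike a ≠ 1, and β(Λ) = 0 for a grouplike β ≠ ε. By (F3),

Tr(σ|X) = Tr(σπ) = λ(e_A)e_B(Λ) = λ(1)ε(Λ)/L. ∎

**Proof of Theorem 3.** By (F3), Tr σ = 0, so Tr(σ|X) = 0. By Theorem 2, this trace is a sum of n/L roots of unity of order dividing L. Apply (F6). ∎

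## 5. Dimension pqr

In this section c = 0. The next proof is the argument of [ZLY, §3], given there for |G(H\*)| prime. We adapt it to any square-free order.

**Proposition 7.** If n is square-free and r = n/|G(H\*)| is prime, then H is semisimple.

*Proof.* Suppose H is not semisimple, and put G = G(H\*). The group G × G acts on the isomorphism classes of simple H-modules by tensoring on the two sides. Let O₀ = G, O₁, …, O_s be the orbits.

For V ∈ O_i, let d_i = dim V, let h_i be the dimension of the projective cover P(V), and let t_i be the order of {β ∈ G : V ⊗ β ≅ V}. These numbers depend only on i. By (F1), applied to the coefficient coalgebra of V, t_i divides d_i². As t_i is square-free, it divides d_i.

Let y_i ∈ H\* be the sum of the characters of a set of representatives for the right G-orbits in O_i. Put D_i = y_i(1). Each of these right orbits has |G|/t_i elements. So the formula n = Σ_V dim V · dim P(V) becomes

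r = Σ_{i=0}^{s} D_i h_i/t_i.  (2)

*Step 1: a lower bound for r.* Since H is not semisimple, Ext¹(k,V) ≠ 0 for some simple V. If dim V = 1, then H\* contains a nontrivial skew-primitive element, which is impossible in square-free dimension [AN] (see also [BD]). So V ∈ O_i for some i ≥ 1.

As H is Frobenius, V is not projective, and the socle of P(V) has dimension d_i. Hence h_i ≥ 2d_i for this i.

Renumber so that D = D₁ is the least of D₁, …, D_s. In (2) we have h_i/t_i ≥ 1 for all i, and h_i/t_i ≥ 2 for some i ≥ 1. The term i = 0 is positive, so

r > (s+1)D.  (3)

*Step 2: an integer matrix.* Let e ∈ H\* be the averaging idempotent of G, and let R ⊂ H\* be the algebra spanned by the characters. The sums v_i = Σ_{V∈O_i} χ_V form a basis of eRe. Put

b = y₁e = (t₁/|G|)v₁ ∈ eRe.

The element bv_j = y₁v_j is the character of a module. So bv_j = Σ_i M_{ij}v_i with nonnegative integers M_{ij}. Evaluating at 1 gives M_{jj} ≤ D. Also M₀₀ = 0, since bv₀ is a multiple of v₁. Together with (3), this gives

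0 < (s+1)D − Tr M < r.  (4)

*Step 3: a congruence.* Let x ∈ H be the character of the regular H\*-module. The tensor square of that module is free of rank n, so x/n is idempotent. Hence, for each H-module U, left multiplication by χ_U on H\* has trace χ_U(x) ∈ nℤ.

Let T be left multiplication by b on eH\*. This space has dimension r by (F1). For j ≥ 1, the element |G|b^j = y₁^j v₀ is a character, so Tr(T^j) ∈ rℤ.

Write the characteristic polynomial of T as φ(t) = t^r + a₁t^{r−1} + ⋯ + a_r. Newton's identities give a₁, …, a_{r−1} ∈ rℤ_{(r)}. A nonzero left integral of H\* lies in eH\* and is an eigenvector of T with eigenvalue b(1) = D. So φ(D) = 0. It follows that φ ∈ ℤ_{(r)}[t] and

φ(t) ≡ t^r − D^r ≡ (t − D)^r (mod r).

Since eRe is a T-stable subspace of eH\*, the characteristic polynomial of M divides φ. Hence Tr M ≡ (s+1)D (mod r). This contradicts (4). ∎

**Proof of Theorem 1(a).** Suppose H is not semisimple. We show that all three conditions fail.

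Theorem 3 excludes L = 1 and L = n. It also excludes prime L, since L does not divide n/L. So L is a product of two of the three primes, and the third prime is a sum of copies of these two. Both must occur in the sum, so the third prime is the largest. Thus L = pq and r = ip + jq with i, j ≥ 1. So condition 1 fails.

By (F4), neither H nor H\* is semisimple, so neither is a group algebra. By Proposition 7, applied to H and to H\*, each of |G(H)| and |G(H\*)| is 1 or a prime. Since lcm(ord g, ord α) = pq, we obtain

{|G(H)|, |G(H\*)|} = {ord g, ord α} = {p, q}.

So condition 2 fails. Also g ≠ 1 and α ≠ ε, so condition 3 fails. ∎

## 6. Dimensions pq and p

In positive characteristic, Tr σ = 0 says only that a cyclotomic integer lies in one prime ideal above c. We use rotation again to show that it lies in all of them.

Let 𝒪 ⊂ ℂ be the ring generated by the roots of unity of order not divisible by c. Fix a ring homomorphism 𝒪 → k. It maps those roots of unity bijectively onto the roots of unity of k, and it is injective if c = 0.

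For an operator A of finite order, let tr A ∈ 𝒪 be its *Brauer trace*: the sum of the lifts of its eigenvalues. It maps to Tr A and is multiplicative on tensor products. Let N be the order of σ, and put F = tr σ.

**Proposition 8.** Suppose c > 0, c ∤ 2n and F ≠ 0. Then all Galois conjugates of F generate the same ideal of ℤ[ζ_N].

*Proof.* By (F2), N divides 2n, so σ is diagonalizable. The conjugates of F are the numbers F_s = tr σ^s with s prime to N. Fix such an s. By Dirichlet's theorem, there is a prime ℓ ≠ c with sℓ ≡ 1 (mod N) that does not divide the norm of F.

Put d = ℓ^j, A = (E_{ℓd})^d and ν = tr E_ℓ. We work in ℤ[ζ_{ℓN}], and we write γ also for its lift.

We first compute two traces. By Lemma 5(b),

tr A^{ℓs} = γ^s F_s^{ℓd−1}.

By Lemma 5(c), tr A = ν · tr C. Choose an eigenbasis of J. Then C permutes the lines spanned by the corresponding basis of W^{⊗ℓ}. An orbit of length ℓ contributes all the ℓ-th roots of some scalar, and their lifts sum to zero. A fixed line is spanned by some w^{⊗ℓ} and contributes the J-eigenvalue of w. So tr C = tr J, and

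tr A = νF^{d−1}.

Every eigenvalue ξ of A satisfies ξ^{ℓN} = 1. If ℓ does not divide the order of ξ, then ξ^{ℓs} = ξ. Otherwise, by Lemma 4, the multiplicity of ξ is divisible by ℓ^{j−a}. As there are finitely many possible ξ, we can choose a independently of ξ and j. Therefore

νF^{d−1} ≡ γ^s F_s^{ℓd−1} (mod ℓ^{j−a}).  (5)

Now F_s^ℓ ≡ F_{sℓ} = F (mod ℓ), and hence F_s^{ℓd} ≡ F^d (mod ℓ^j). Multiply (5) by FF_s and cancel F^d, which is invertible modulo powers of ℓ. This gives

νF_s ≡ γ^s F (mod ℓ^{j−a}).

Neither side depends on j, so νF_s = γ^s F. Thus F/F_s is an algebraic integer of norm 1, that is, a unit. ∎

**Corollary 9.** Suppose c ∤ 2n, ord g = L and Tr σ = 0. Let X = He as in Lemma 6. If c = 0 or c > n/L, then F = 0 and tr(σ|X) = 0.

*Proof.* For c = 0 this is Lemma 6, so let c > 0. For a ∈ ⟨g⟩, put Q_a(h) = σ(h)a and Q′_a(h) = a⁻¹σ(h). These two operators are conjugate under S. The bijection Φ₂(h ⊗ y) = h₁ ⊗ h₂y satisfies

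(Q_a ⊗ σ)Φ₂ = Φ₂(Q_a ⊗ Q′_a).

Hence F · tr Q_a = (tr Q_a)², so tr Q_a is 0 or F. Since tr Q₁ = F, we get

τ := tr(σ|X) = (1/L) Σ_a tr Q_a = (u/L)F for some integer u ≥ 1.

Suppose F ≠ 0. By Proposition 8, τ generates a nonzero Galois-stable ideal of ℤ[ζ_N]. By Lemma 6, τ lies in one prime above c, so it lies in all of them. As c is unramified, τ/c is a nonzero algebraic integer. But all its conjugates have absolute value at most (dim X)/c < 1, which is impossible. Thus F = τ = 0. ∎

For even dimensions we need a parity observation of Ng [N1, Corollary 2.2]. We include a proof valid whenever c ≠ 2.

**Lemma 10.** If c ≠ 2 and L is odd, then the integer tr σ^L is congruent to n modulo 4.

*Proof.* Put θ = σ^L and η(y) = σ(y ↼ α). Then θ² = id and η^L = θ. By (F3), λ(xy) = λ(η(y)x). Taking x = 1 gives λη = λ, so the form λ(xy) is θ-invariant. It is therefore nondegenerate on the (−1)-eigenspace H₋ of θ.

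Comparing the determinants of the Gram matrix on H₋ and of its transpose gives det(η|H₋) = 1. Since η^L = −1 on H₋, the dimension of H₋ is even. Finally, tr θ = n − 2 dim H₋. ∎

We will use the following elementary fact. If ℓ is prime and a sum of w complex roots of unity of ℓ-power order is zero, then ℓ divides w.

**Proof of Theorem 1(b).** The hypothesis gives c ∤ 2n. By (F3) and (F5), it suffices to show Tr σ ≠ 0. Suppose Tr σ = 0.

*Case L = pq.* The space X of Lemma 6 is a line, so Tr(σ|X) ≠ 0. This contradicts Lemma 6.

*Case L = 1.* If n is odd, then σ = id by Theorem 2, so Tr σ = n ≠ 0. If n = 2q, then by Lemma 10, F/2 is an odd integer of absolute value at most q. So F is nonzero in k, again a contradiction.

*Case L prime.* Replacing H by H\* if necessary, assume ord g = L. Since n/L ≤ q, Corollary 9 gives F = tr(σ|X) = 0.

We claim that the order of σ is a power of L. For odd n this is Theorem 2, and for L = 2 it is (F2). In the remaining case n = 2q and L = q. The integer f = tr σ^q then satisfies

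f ≡ F^q = 0 (mod q),  f ≡ 2 (mod 4),  |f| ≤ 2q.

So f = ±2q. Since σ^q fixes 1, it is the identity. This proves the claim.

Now tr(σ|X) = 0 forces L to divide dim X = n/L, which is false. ∎

**Proof of Theorem 1(c).** If L = p, then H or H\* is k[C_p]. This Hopf algebra is self-dual because c ≠ p.

Otherwise L = 1 and σ² = id. If c = 2, then σ is unipotent. If c ≠ 2 and p is odd, then σ = id by Theorem 2. If p = 2, then σ = id by Lemma 10, since σ(1) = 1. In every case Tr σ = p ≠ 0, and (F3) and (F5) finish the proof. ∎
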